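\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\FF}{\mathbf F_2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathsf C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cone}{\operatorname{cone}}

\begin{document}

\title{The Conjugacy Problem for Fundamental Groups of Spaces of Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental group of the space of smooth hypersurfaces of degree $d$ in $\PP^n$ has unsolvable conjugacy problem for all $n\ge3$ and all large $d$. The same holds for the discriminant complement in a versal unfolding of the Fermat singularity.

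The proof uses L\"onne's presentation to let these groups act on a category of matrix factorisations, and recovers from this action the free homotopy class of the path along which a node travels.
\end{abstract}

\section{Introduction}

Smooth hypersurfaces of degree $d$ in $\PP^n$ are parameterised by the complement $\cU_{n,d}$ of the discriminant in $\PP\operatorname{Sym}^d\CC^{n+1}$. Its fundamental group $\Gamma_{n,d}$ is the spherical braid group if $n=1$. Since the work of Dolgachev and Libgober \cite{dl} it has been studied as a braid group of higher dimension. It has a local companion $B_{n,d}$, the fundamental group of the discriminant complement in a versal unfolding of
$$x_1^d+\dots+x_n^d .$$
L\"onne \cite{l1,l2} found finite presentations for both groups, and they closely resemble those of Artin. The classical presentations lead to algorithms:

\begin{thm}[Garside \cite{ga}, Brieskorn and Saito \cite{bs}, Deligne \cite{de}]
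The fundamental group of the discriminant complement of a simple singularity has solvable word and conjugacy problems.
\end{thm}

We show that this does not extend to the groups $\Gamma_{n,d}$ and $B_{n,d}$.

\begin{main}
There is an integer $d_0$ such that for all $n\ge3$ and $d\ge d_0$ the conjugacy problem is unsolvable in $\Gamma_{n,d}=\pi_1(\cU_{n,d})$ and in $B_{n,d}$.
\end{main}

\paragraph{1.)}
The theorem concerns each of these groups separately. For a single large degree, no algorithm decides whether two loops of smooth surfaces in $\PP^3$ are freely homotopic. In particular none of the groups is a Garside group of finite type, biautomatic, CAT(0) or conjugacy separable, since each of these properties would provide an algorithm. By Zariski's theorem on plane sections, the result also applies to the complement of the curve with nodes and cusps cut from the discriminant by a generic plane.

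\paragraph{2.)}
Earlier work studies $\Gamma_{n,d}$ mostly through its monodromy in arithmetic groups and mapping class groups; see Carlson and Toledo \cite{ct} and the account by Salter \cite{sa}. Our source of undecidability is Mihailova's subgroup of a product of free groups \cite{mih}. Miller \cite{mil} constructed groups with unsolvable conjugacy problem inside such products, and also among extensions of free groups by free groups. Related undecidability results concern Hurwitz equivalence \cite{lt} and Liouville domains \cite{se3}.

It would not suffice to find a subgroup with unsolvable conjugacy problem, because the classical braid groups already contain such subgroups. The difficulty is to control an arbitrary conjugating element of $\Gamma_{n,d}$.

\paragraph{3.)}
We construct an affine surface $E$ whose fundamental group $G$ has unsolvable conjugacy problem (section \ref{surface}). We then move two nodes along loops in a thickening of $E$ (section \ref{families}). The ambient hypersurface is simply connected, so its topology seems to forget these loops. To recover them we let a central extension of $\Gamma_{n,d}$ act on a triangulated category (section \ref{twists}). A rotation of the thickening shifts the grading of the objects inside it, which forces a conjugating element to keep them near $E$ (section \ref{shifts}). Being rigid, they lift to the $G$-cover, where the loops are visible again (section \ref{holonomy}).

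The twist functors are those of Seidel and Thomas \cite{st}. The use of grading shifts goes back to Seidel \cite{se1}, and so does the use of equivariance of rigid objects in Picard--Lefschetz theory \cite{se4}. We combine the latter with a tower argument in the manner of Papakyriakopoulos and Howie \cite{ho}.

\section{a fibred surface}\label{surface}

Let $\varphi_1,\dots,\varphi_k$ be distinct rational functions, and let $Z\subset\CC$ be a finite set containing their poles and all points where two of them agree. Then
$$E\quad=\quad\{(x,y)\mid x\notin Z,\ y\ne\varphi_j(x)\text{ for all }j\}$$
is a bundle over $\CC-Z$. We write $G=\pi_1(E)$, and $N$ for the fundamental group of a fibre, a free normal subgroup. The monodromy is by pure braids, so $G$ has a bi-invariant total order \cite{kr}. Consequently $\FF[G]$ has no zero divisors, and every non-trivial finitely generated subgroup of $G$ maps onto $\ZZ$.

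Let $F$ be free of rank two. Fix a finitely generated subgroup $H\subset F\times F$ with unsolvable membership problem \cite{mih}.

\begin{prop}\label{wild}
There are a surface $E$ as above with $k\ge2$, an element $\gamma\in N$, and elements $\gamma_v\in N$ computable from $v\in F\times F$, with the following properties. Each $\gamma_v$ has the same class as $\gamma$ in $H_1(N)$, and it is conjugate to $\gamma$ in $G$ if and only if $v\in H$.
\end{prop}

\begin{proof}
We use a standard fact on point pushing \cite{kra,kls}. Let $C\subset\CC$ be finite, and let the Jordan curve $\sigma$ enclose a point $b\notin C$ and at least two points of $C$. Pushing $b$ along $u\in\pi_1(\CC-C,b)$ preserves the free homotopy class of $\sigma$ in $\CC-C-\{b\}$ if and only if $u$ belongs to the subgroup $A_\sigma$ of loops inside $\sigma$.

For $j=1,2$ take $C_j$ to consist of four points, two of them inside $\sigma_j$. Write $\pi_1(\CC-C_j,b)=F*A_{\sigma_j}$. Choose a smooth wedge of circles $O\subset\CC$ with vertex $o$, with one circle for each generator of $H$. Rational functions are dense in the continuous functions on $O$. So there are rational functions $\psi_j:(O,o)\to(\CC-C_j,b)$ such that $(\psi_{1*},\psi_{2*})$ maps $\pi_1(O)$ onto $H$.

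Let $Z_0\subset\PP^1-O$ be a finite set which contains $\infty$, the sets $\psi_j^{-1}(C_j\cup\{\infty\})$, and at least two points of each component of $\PP^1-O$. Let $O'$ be a regular neighbourhood of $O$ missing $Z_0$, and number its complementary discs by $j\ge3$. Let $\psi_j$ be a M\"obius map whose pole is a point of $Z_0$ in the $j$-th disc. Put $C_j=\psi_j(Z_0)-\{\infty\}$, and let $\sigma_j$ be the image of the boundary of that disc.

After translations, the sets $C_j\cup\sigma_j\cup\psi_j(O)$, $j\ge1$, lie in disjoint discs $U_j$. Define $E$ by all the functions $\psi_j$ and all the constants in the $C_j$, with $Z$ containing $Z_0-\{\infty\}$ and missing $O$. In the fibre over $o$ choose a base point outside the $U_j$. Join it to each $\sigma_j$ by a tail which avoids the other discs and the inside of $\sigma_j$. Let $\gamma$ be the product of the resulting loops. For $v=(v_1,v_2)$, obtain $\gamma_v$ from $\gamma$ by pushing $\psi_j(o)$ along $v_j$ inside $U_j$ for $j=1,2$.

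If $v\in H$, then $v$ is the image of a loop in $O$. The monodromy of this loop takes $\gamma$ to $\gamma_v$, since for $j\ge3$ it moves $\psi_j(o)$ only inside $\sigma_j$. Hence $\gamma$ and $\gamma_v$ are conjugate in $G$.

Conversely, suppose they are conjugate by an element over $u\in\pi_1(\CC-Z)$. Fill in all punctures outside $U_j$. For $j\ge3$ we get $\psi_{j*}u\in A_{\sigma_j}$, so $u$ can be moved off the $j$-th disc in $\PP^1-Z_0$. Now $\pi_1(\PP^1-Z_0)$ is the group of a star-shaped graph of groups with centre $\pi_1(O')$ and one leaf for each disc. Hence the image of $u$ lies in $\pi_1(O')=\pi_1(O)$. For $j=1,2$ the elements $\psi_{j*}u$ and $v_j$ of $F$ lie in the same coset of $A_{\sigma_j}$. They are therefore equal, and $v\in H$.
\end{proof}

\section{families of affine surfaces}\label{families}

The aim of this section is to turn loops in $E$ into elements of a group $B_{3,r}$. Nothing here depends on $n$ or $d$.

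Let $D(x,y)$ be a reduced equation of $\CC^2-E$. We embed $E$ in $\CC^3$ as the zero set of $g=zD-1$. Blow up the weighted plane $\PP(1,2,1)\supset\CC^2$, over singular points of $D$ and over points at infinity, so as to get a smooth compactification of $E$ which maps to $\PP^3$ and has a simple normal crossing boundary $\partial$.

Fix integers $4<e<r$ with $r>2\deg g$, and general forms $P_e,P_r$ of these degrees in $x,y,z$. We take $P_r$ close to $x^r+y^r+z^r$. By Bertini's theorem, the curves which these forms define meet $\partial$ transversally, in disjoint sets of smooth points. For $k=e,r$ let $\cP_k$ be the affine space of polynomials with leading form $P_k$. Let $\cP_k^\circ$ consist of those for which $0$ is a regular value on $E$.

The zero curves of all members of $\cP_k$ meet $\partial$ transversally in the same points. No member has a critical point on $E$ near $\partial$, and this holds uniformly on compact subsets of $\cP_k$. The discriminant $\cP_k-\cP_k^\circ$ is the image of an affine bundle over $E$, and so it is irreducible. Hence
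$$\Pi\quad=\quad\pi_1(\cP_e^\circ)$$
is generated by finitely many meridians, and all meridians are conjugate.

\subsection{curves on $E$}

\begin{lemma}\label{layer}
Let $q$ range over a compact family of polynomials of degree less than $k$, with constant orders along the components of $\partial$. Suppose their zero curves meet $\partial$ transversally, in smooth points where $P_k\ne0$. Then there is a neighbourhood of $\partial$ in which all curves $\{P_k+\lambda q=0\}\cap E$ with $|\lambda|\gg0$ are smooth.
\end{lemma}

\begin{proof}
Near a point of $\partial$ the equation is $h+P_k/\lambda=0$, where $h$ is a unit times a monomial vanishing on $\partial$. The coordinates can be chosen to vary continuously in the family. If $P_k\ne0$ at the point, we absorb the units and get a non-zero level of a monomial. Otherwise $P_k$ and an equation $\zeta$ of $\partial$ are coordinates, and $h$ is a unit times $\zeta^\alpha$ with $\alpha>0$. Then $\partial h/\partial\zeta$ does not vanish off $\partial$.
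\end{proof}

Outside this neighbourhood $q+P_k/\lambda$ is a small perturbation of $q$. So compact families of smooth curves give families of smooth curves, nodes persist, and meridians give meridians.

\begin{lemma}\label{nodes}
There are commuting meridians $m_1,m_2\in\Pi$, an element $s\in\Pi$ and a homomorphism $\rho:N\times N\to\Pi$ such that:
\begin{enumerate}
\item the image of $\rho$ commutes with $m_1$ and $m_2$;
\item conjugation by $s$ exchanges $m_1,m_2$ and fixes each $\rho(\beta,\beta)$;
\item if $\beta,\beta'\in N$ are conjugate in $G$, then $\rho(\beta,\beta)$ and $\rho(\beta,\beta')$ are conjugate by an element commuting with $m_1$ and $m_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cX$ be the space of pairs of points $(x_i,y_i)\in E$ with $x_1\ne x_2$. We work over a compact deformation retract which is invariant under the exchange of the points. Put $a=(x-x_1)(x-x_2)$, and let $l(x)$ be the affine function with $l(x_i)=y_i$. The curve
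$$a^2-\varepsilon^2(y-l)^2\quad=\quad0$$
consists of two parabolas. In $\CC^2$ they meet only in the two given points, and transversally.

For small $\varepsilon$ this family satisfies the hypotheses of lemma \ref{layer}. Indeed, the parabolas meet the vertical lines of $D$ far from the singular points of $D$. They meet the line at infinity transversally at $y/x^2=\pm1/\varepsilon$. They meet the graph of $\varphi_j$ where $(\varphi_j-l)/a=\pm1/\varepsilon$. The rational function on the left has pole orders which are constant on $\cX$, so for small $\varepsilon$ the solutions are simple and lie outside $Z$. All these boundary points map to the points at infinity of the $y$-axis or the $z$-axis, where $P_e\ne0$.

Now subtract the affine function of $x$ with values $\eta_i$ at $x_i$, where $\eta_1,\eta_2$ range over a very small circle. This smooths both nodes. Lemma \ref{layer} yields a homomorphism
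$$\pi_1\big((\cX\times S^1\times S^1)/\text{exchange}\big)\longrightarrow\Pi .$$
Choose the base point with $x_1,x_2$ close to $o$, and with $y_1=y_2$, $\eta_1=\eta_2$. The two circles give $m_1,m_2$. The product $E_{x_1}\times E_{x_2}$ of two fibres gives $\rho$, and a half turn exchanging $x_1,x_2$ gives $s$. Then (1) is clear, and (2) holds because $E$ is trivial over a disc about $o$. For (3) use the subspace $E_{x_1}\times(E-E_{x_1})$ of $\cX$. The group $\pi_1(E-E_{x_1})$ maps onto $G$, and isomorphically on the normal subgroup $N$.
\end{proof}

Next apply lemma \ref{layer} with $k=r$ to a compact deformation retract of $\cP_e^\circ$, and let $\lambda$ run through a large circle $c$. We obtain a homomorphism
\begin{equation}\label{rot}
\Pi\times\langle c\rangle\longrightarrow\pi_1(\cP_r^\circ).
\end{equation}

\subsection{the thickening}

For $p\in\cP_r$ and a large constant $K$ consider the polynomial $p+Kg^2$ on $\CC^3$. Its leading form is still $P_r$.

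\begin{lemma}\label{thick}
Let $p$ range over a compact set. There is a ball in $\CC^3$ such that for $K\gg0$ the surfaces $p+Kg^2=0$ are smooth outside the ball and transversal to its boundary. The part $W_p$ inside the ball lies in a tubular neighbourhood of $E$. In the normal coordinate $\xi=\sqrt K g$ its equation converges, with all derivatives, to $p|_E+\xi^2$.
\end{lemma}

\begin{proof}
Near the plane at infinity the equation is $h+p/K=0$, where $h$ is $g^2$ homogenised to degree $r$. Suppose that affine singular points converge to a point at infinity as $K\to\infty$. At these points $h\ne0$, for otherwise $p$ and $dp$ would vanish there, although $P_r$ is non-singular. If $P_r\ne0$ at the limit point, then $|dh|\le\mathrm{const}\cdot|h|$ along the sequence, against the \L ojasiewicz inequality.

Otherwise $dp$ spans a limit of the lines $\CC\,dh$. Take a stratification of $\{h=0\}$, compatible with the plane at infinity, which satisfies Thom's condition $a_h$ \cite{hi}. Then $dp$ vanishes on the stratum of the limit point. This is impossible, since the general curve $P_r=0$ is transversal to all strata at infinity.

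On bounded sets the assertions on the tubular neighbourhood and on convergence are immediate. Large spheres are transversal to $E$ and to all the curves $\{p=0\}\cap E$, which gives the remaining claim.
\end{proof}

Choose a compact set $\Omega\subset\cP_r$ which is the product of a large ball of polynomials without constant term and a much larger disc of constants. It is to contain the families used for (\ref{rot}), and to have no singular member over the boundary of the disc. Fix $K\gg0$, and let $\Omega^\circ$ be the set of $p\in\Omega$ with $W_p$ smooth. Then (\ref{rot}) lifts to a homomorphism to $\pi_1(\Omega^\circ)$ which takes meridians to meridians.

The discriminant in $\Omega$ is a finite branched cover of the ball. By the argument of Zariski and van Kampen, $\pi_1(\Omega^\circ)$ is generated by a geometric basis $\tau_q$, $q\in Q$, of a generic disc of constants. We extend it to a geometric basis $\tau_1,\dots,\tau_\mu$ of the whole line of constants, where $\mu=(r-1)^3$, with Lagrangian vanishing spheres $L_1,\dots,L_\mu$. By lemma \ref{thick}, those with index in $Q$ can be taken inside the Stein subdomain $W$ belonging to the base point.

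Rescaling the variables brings all our polynomials close to $x^r+y^r+z^r$. We get homomorphisms
$$\Pi\times\langle c\rangle\longrightarrow\pi_1(\Omega^\circ)\longrightarrow B_{3,r},$$
and the $\tau_j$ become a distinguished basis of this singularity. We use the same letters for elements and their images. The projections $W_p\to E$ define a family of $G$-covers $\tilde W_p$.

\begin{lemma}\label{top}
Let $V_1,V_2\subset W$ be the vanishing spheres of $m_1,m_2$.
\begin{enumerate}
\item Their classes in $H_2(W;\FF)$ are distinct.
\item The monodromy of $c^M\rho(\beta_1,\beta_2)$ takes a suitable fixed lift $\tilde V_i\subset\tilde W$ to $\beta_i\tilde V_i$.
\item The monodromy of $c$ reverses the orientation of $V_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two spheres vanish at different nodes of one surface. So they are part of a distinguished basis, which gives (1). Along the loop in (2), the sphere $V_i$ stays in a small ball about the point $(x_i,y_i)$, which travels along $\beta_i$. Along $c$ the local model of the surface is $\lambda(\zeta_1^2+\zeta_2^2-\eta)+\xi^2=0$. A full turn of $\lambda$ acts on its vanishing sphere by the reflection $\xi\mapsto-\xi$.
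\end{proof}

\section{twist functors}\label{twists}

We now construct the action which will tell conjugacy classes apart. Let $I=\{1,\dots,d-1\}^n$, and write $i\to j$ if $i-j$ is a non-zero element of $\{0,1\}^n$. Let $\tilde\Gamma_{n,d}$ be the fundamental group of the space of non-singular forms.

\begin{thm}[L\"onne \cite{l1,l2}]\label{pres}
The group $B_{n,d}$ is generated by the meridians $t_i$, $i\in I$, of the standard product basis of vanishing cycles, with defining relations
\begin{enumerate}
\item $t_it_j=t_jt_i$ if neither $i\to j$ nor $j\to i$,
\item $t_it_jt_i=t_jt_it_j$ if $i\to j$,
\item $t_it_jt_kt_i=t_jt_kt_it_j$ if $i\to j\to k$ and $i\to k$.
\end{enumerate}
Let $\delta$ be the product of the $t_i$ in decreasing lexicographic order. Then $\tilde\Gamma_{n,d}$ is obtained by adding the relations
\begin{enumerate}\setcounter{enumi}{3}
\item $t_i$ commutes with $(t_i^{-1}\delta)^{d-1}$.
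\end{enumerate}
The group $\Gamma_{n,d}$ is its quotient by a central element of non-zero exponent sum.
\end{thm}

Relation (3) is sensitive to the order of its three letters. We have written them in the order in which they occur in $\delta$.

Let $R=\CC[x_0,\dots,x_n]/(\sum x_k^d)$, $d\ge3$. It is graded by the abelian group with generators $\vec x_k,\vec c$ and relations $d\vec x_k=\vec c$. Let $\cD$ be its graded singularity category, or equivalently the category of graded matrix factorisations. We recall its basic properties, cf.\ \cite{fu}.

There is an identification $(\vec c\,)=[2]$, and the Serre functor is $\nu=(-\sum\vec x_k)[n+1]$. The category is generated by the translates $\CC(\vec\ell\,)$ of the residue field. The morphisms from $\CC$ to its shifted translates form an exterior algebra on classes $\CC\to\CC(-\vec x_k)[1]$. The $\CC(\vec\ell\,)$ with all coordinates of $\vec\ell$ between $1$ and $d-1$ form a full exceptional collection.

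Let $\Lambda$ be the abelian group generated by $[1]$ and $\nu$. Its only relation is $\nu^d=[(n+1)(d-2)]$. So there is a homomorphism $\deg:\Lambda\to\mathbf Q$ with
$$\deg[1]=1,\qquad \deg\nu=\kappa:=\frac{(n+1)(d-2)}d .$$
Put $\Hom^\Lambda(X,Y)=\bigoplus_{\lambda\in\Lambda}\Hom(X,\lambda Y)$, a space of finite dimension. Write $X\sim Y$ if $X\cong\lambda Y$ for some $\lambda$. All thick subcategories are understood to be $\Lambda$-invariant.

We call $X$ \emph{spherical} if $\Hom^\Lambda(X,X)$ has dimension two. By Serre duality it then lies in degrees $0$ and $\nu$. The twist
$$T_XY\quad=\quad\cone\Big(\bigoplus_\lambda\Hom(\lambda X,Y)\otimes\lambda X\to Y\Big)$$
is an autoequivalence; see \cite{st}, and \cite{bpp} for this cyclic version. It depends only on the class of $X$ under $\sim$. We have $T_XX\cong\nu^{-1}X[1]$, and $\Psi T_X\Psi^{-1}=T_{\Psi X}$ for every exact autoequivalence $\Psi$. Here and below, equations between functors are only claimed on isomorphism classes of objects.

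The next lemma is the usual factorisation of a twist, cf.\ \cite{hs}.

\begin{lemma}\label{prod}
Let $\iota$ be a dg functor to $\cD$, with right adjoint $\iota^!$, from a $\Lambda$-graded category with a full exceptional collection $E_1,\dots,E_k$. Suppose the $\iota E_j$ are spherical and $\iota$ is bijective on $\Hom^\Lambda(E_i,E_j)$ for $i<j$. Then $T_{\iota E_1}\cdots T_{\iota E_k}Y\cong\cone(\iota\iota^!Y\to Y)$.
\end{lemma}

\begin{proof}
Suppose $\iota Z\to Y$ induces bijections $\Hom^\Lambda(E_i,Z)\to\Hom^\Lambda(\iota E_i,Y)$ for $i\le j$. Replace $Z$ by its left mutation through $E_j$, and $Y$ by $T_{\iota E_j}Y$. The cone does not change, and we again have bijections for $i<j$. Starting from $Z=\iota^!Y$ and $j=k$, we end with $Z=0$.
\end{proof}

Put $S_i=\CC(\sum_{k\ge1}i_k\vec x_k)[-\sum i_k]$ for $i\in I$. These objects are spherical. For $i\to j$, the space $\Hom^\Lambda(S_i,S_j)$ is a line in degree $0$, and $\Hom^\Lambda(S_j,S_i)$ is its dual in degree $\nu$. There are no other morphisms between distinct $S_i$.

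\begin{prop}\label{action}
The rule $t_i\mapsto T_{S_i}$ defines an action of $\tilde\Gamma_{n,d}$ on the isomorphism classes of objects of $\cD$.
\end{prop}

\begin{proof}
Relation (1) is clear. For $i\to j$ the cone of $S_i\to S_j$ is both $T_{S_i}S_j$ and a shift of $T_{S_j}^{-1}S_i$, which gives (2). Given (2), relation (3) says that $t_it_jt_i^{-1}$ commutes with $t_k$. It holds because the composite $S_i\to S_j\to S_k$ is non-zero, so that the cone is orthogonal to $S_k$.

Apply lemma \ref{prod} to the direct image from the singularity category of $R/x_0$. There the $S_i$, in decreasing order, form a full exceptional collection in the $\Lambda$-graded sense. The cone of $\iota\iota^!Y\to Y$ is $Y(\vec x_0)$. Hence $\delta$ acts as $(\vec x_0)$.

For (4) we may translate $S_i$ to $\CC$. Let $N_j$ be the module $\CC[x_0]/x_0^j$ with socle in degree zero. Consider the sequences
$$0\to\CC\to N_{j+1}\to N_j(\vec x_0)\to0 .$$
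The last term has composition factors $\CC(m\vec x_0)$, $1\le m\le j$. Those with $1<m<d-1$ are orthogonal to $\CC$. So for $j\le d-2$ the extension class spans $\Hom^\Lambda(N_j(\vec x_0),\CC)$, and $T_\CC^{-1}\delta N_j\cong N_{j+1}$. The module $N_d$ is perfect over $R$, hence $\delta N_{d-1}\cong\CC[1]$. Altogether $(T_\CC^{-1}\delta)^{d-1}\CC\sim\CC$, which is (4).
\end{proof}

\section{shifts}\label{shifts}

From now on $n\ge3$, and $d$ is large compared with $r$. The indices $(i_1,i_2,i_3,1,\dots,1)$ with $i_k<r$ define a homomorphism $B_{3,r}\to B_{n,d}$. Through it the elements of section \ref{families} act on $\cD$. We show that an object which they shift rapidly must lie near the vanishing cycles involved.

For $Z\ne0$ let $m(Z)$ be the least degree occurring in $\Hom^\Lambda(Z_*,Z)$, where $Z_*$ is a fixed generator of $\cD$. Thus $m(\lambda Z)=m(Z)-\deg\lambda$. Every object is built from finitely many shifts of summands of $Z_*$, and this has two consequences. For fixed $Y$ we have $\Hom(Y,Z)=0$ once $m(Z)$ is large. And a fixed autoequivalence changes $m$ by a bounded amount.

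\begin{lemma}\label{recog}
Let $X,X_1,X_2,Y$ be spherical.
\begin{enumerate}
\item If $T_X=T_Y$, then $X\sim Y$.
\item If $T_{X_1},T_{X_2}$ commute and $m((T_{X_1}T_{X_2})^jY)$ is unbounded above for $j>0$, then $Y\sim X_1$ or $Y\sim X_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $m(T_X^jY)$ is unbounded above. Then the natural map $Y\to T_X^jY$ vanishes for some $j>0$. So $Y$ is a summand of the shifted cone, and lies in the thick subcategory $\langle X\rangle$. Since $\kappa>1$, the endomorphism algebra of $X$ is formal for degree reasons. By Koszul duality $\langle X\rangle$ is the category of finite-dimensional graded modules over a polynomial ring in one variable. An indecomposable module of length $k$ has $\Hom^\Lambda$ of dimension $2k$ to itself. Hence $Y\sim X$.

This proves (1), because there $T_XY\cong\nu^{-1}Y[1]$. In (2) we then have $T_{X_1}X_2\cong\lambda X_2$ for some $\lambda$. If $\Hom^\Lambda(X_1,X_2)\ne0$, then $\deg\lambda=1-\kappa$, and so $X_1\sim X_2$. Thus $\langle X_1,X_2\rangle$ is either $\langle X_1\rangle$ or an orthogonal sum. It contains the indecomposable object $Y$ by the argument above.
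\end{proof}

\subsection{the subcategory of the small singularity}

Let $\cD_0$ be the thick subcategory generated by the $(r-1)^3$ objects $S_i$ belonging to $B_{3,r}$. Let $A$ be their endomorphism algebra in degree zero. It is the tensor cube of the linear quiver of type $A_{r-1}$ with radical square zero. So its Serre functor satisfies $\nu_A^r=[r\theta]$, where $\theta=3-6/r$. The full graded endomorphism algebra is the trivial extension $\hat A=A\oplus A^\vee$, with $A^\vee$ in degree $\nu$. Note that
\begin{equation}\label{gap}
\kappa-1-\theta\quad\ge\quad 6/r-8/d\quad>\quad0 .
\end{equation}

\begin{lemma}\label{formal}
If $d$ exceeds a bound depending only on $r$, then $\cD_0$ is equivalent to the category of perfect $\Lambda$-graded $\hat A$-modules.
\end{lemma}

\begin{proof}
By Kadeishvili's criterion, cf.\ \cite{st}, it suffices to show that $HH^p(\hat A,\hat A)$ vanishes in internal degree $[2-p]$ for $p\ge3$. Give $A^\vee$ weight one. A class of weight $-w$ has this degree only if $d\mid w$ and $p=2+w\kappa$. In particular $w\ge d$.

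The bar resolution relative to $A$ filters the Hochschild complex, with graded pieces
$$R\Hom_{A\otimes A^{op}}\big((A^\vee)^{\otimes^L_Aj}[j],\hat A\big).$$
Only $j=w$ and $j=w+1$ contribute in weight $-w$. The $j$-th tensor power is $\nu_A^jA$, whose cohomology lies within bounded distance of degree $-j\theta$. Since $A\otimes A^{op}$ has finite global dimension, a non-zero class has $p\le w(1+\theta)+C$, with $C$ depending only on $r$. By (\ref{gap}) this is impossible for $w\ge d\gg0$.
\end{proof}

Let $\iota:D^b(A)\to\cD_0$ be extension of scalars. For exceptional objects it turns mutations into twists. The directed Fukaya category of the product basis of $x^r+y^r+z^r$ is $A$, by Futaki and Ueda \cite{fu}. Hurwitz moves induce mutations of directed Fukaya categories, by Seidel \cite{se2}. (Reversing the order convention replaces all categories by their opposites, and $A\cong A^{op}$.)

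Therefore the distinguished basis $\tau_1,\dots,\tau_\mu$ acts by twists along objects $X_j=\iota E_j$, where the $E_j$ form a full exceptional collection in $D^b(A)$. The $A_\infty$ endomorphism algebra of the $E_j$ is the directed Fukaya category $\cA$ of $L_1,\dots,L_\mu$. By Serre duality for $A$, that of the $X_j$ is the trivial extension $\cA\oplus\cA^\vee$.

We pass to the Koszul dual, cf.\ \cite{ke}. Give a morphism $L_i\to L_j$ of $\cA$ the weight $j-i$, and its dual the weight $\mu-j+i$. Then $\cA\oplus\cA^\vee$ is augmented over $\CC^\mu$, with augmentation ideal of positive weight. Let $\sC$ be the cobar construction on its dual. This is the cofibrant dg path algebra of a finite quiver. The quiver has vertices $1,\dots,\mu$, a loop at each vertex, and a pair of opposite arrows for each intersection point of two of the $L_j$. The category $\cD_0$ embeds in the derived category of $\sC$-modules with finite-dimensional cohomology, and $X_j$ becomes the simple module at $j$.

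We use two standard properties of such algebras. By homotopy transfer, each of these modules has a model with zero differential, and so it has a dimension vector and a \emph{support}. And $R\Hom$ between two such models is the total complex of
\begin{equation}\label{two}
\bigoplus_{\text{vertices }i}\Hom(Y_i,Y'_i)\longrightarrow\bigoplus_{\text{arrows }i\to j}\Hom(Y_i,Y'_j),
\end{equation}
which involves only the full subquiver on their supports.

\begin{prop}\label{escape}
Let $\Theta$ be a word in the $\tau_q^{\pm1}$, $q\in Q$, and let $\cY$ be a finite set of non-zero objects of $\cD$. Suppose there are numbers $a_j\to\infty$ such that for each $Y\in\cY$ the object $\Theta^jY$ is an iterated extension of objects $\lambda Y'$ with $Y'\in\cY$ and $\deg\lambda\le-a_j$. Then every member of $\cY$ lies in $\cD_0$ and is supported on $Q$.
\end{prop}

\begin{proof}
By lemma \ref{prod}, the ordered product of the twists along the generators $S_i$ of $\cD_0$ takes $\iota E'$ to $\nu^{-1}\iota(\nu_AE')[1]$ for every $E'\in D^b(A)$. Its $r$-th power $\Delta$ therefore shifts each of these $S_i$ by an element of degree $r(1+\theta-\kappa)<0$. So $m(\Delta^kZ)\to\infty$ for $Z\in\cD_0$.

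For arbitrary $Z$, the cone of $Z\to\Delta Z$ is an iterated extension of objects $\lambda S_i\in\cD_0$ with $\deg\lambda\le C-m(Z)$, where $C$ is independent of $Z$. Further applications of $\Delta$ only lower these degrees. Hence
\begin{equation}\label{low}
m(\Delta^kZ)\quad\ge\quad m(Z)-C'\qquad\text{for all $Z$ and all }k\ge0 .
\end{equation}
Take $Z=\Theta^jY$ with $j$ large. By hypothesis and (\ref{low}), $\Hom(Y,\Delta^kZ)=0$ for all $k$. Now $Y$ and $Z$ are joined by a finite zigzag of morphisms with cones in $\cD_0$. For $k\gg0$ these induce bijections on $\Hom(Y,\Delta^k\,\cdot\,)$. So the natural map $Y\to\Delta^kY$ vanishes, and $Y\in\cD_0$.

Finally let $i\notin Q$. The cohomology of a module at the vertex $i$ is not changed by twists along the $X_q$. For $\Theta^jY$ it lies in degrees tending to infinity, since $\cY\subset\cD_0$. So it is zero.
\end{proof}

\subsection{the shift of the rotation}

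Each meridian of $\Pi$ is conjugate in $\pi_1(\Omega^\circ)$ to some $\tau_q$. So it acts as the twist along a spherical object supported on $Q$. Let $Y_1,Y_2$ be the objects belonging to $m_1,m_2$.

\begin{lemma}\label{shift}
For all but finitely many of our pairs $(n,d)$ there is $\lambda_c\in\Lambda$ of non-zero degree such that $cY\cong\lambda_cY$ for the object $Y$ of every meridian of $\Pi$.
\end{lemma}

\begin{proof}
Since $c$ commutes with $m_1$, lemma \ref{recog} gives $cY_1\cong\lambda_cY_1$. The other objects are images of $Y_1$ under $\Pi$, so they have the same shift.

The words in twists which define $Y_1$ and $c$ can also be evaluated on perfect $\hat A$-modules graded by the free abelian group on $[1]$ and $\nu$. This category does not depend on $(n,d)$. Its morphism spaces, summed over the kernel of the map to $\Lambda$, give those of $\cD_0$. As $\Hom(Y_1,Y_1)=\CC$, some component of our isomorphism is again an isomorphism. So $\lambda_c=[a]\nu^b$, with integers $a,b$ independent of $(n,d)$.

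Set $\nu=1$ in the Grothendieck group. Then the Euler form becomes the symmetrised Euler form of $A$, and the twists become the Picard--Lefschetz reflections of the Milnor lattice in dimension two. By lemma \ref{top}(3), $a$ is odd. Hence $a+b\kappa$ vanishes for at most one value of $\kappa$, and each value comes from only finitely many pairs $(n,d)$.
\end{proof}

\section{holonomy}\label{holonomy}

It remains to extract information about $G$ from objects supported on $Q$. Let $\cS$ be the set of spherical objects of $\cD_0$ with this property.

By the maximum principle, holomorphic polygons with boundary on the $L_q$, $q\in Q$, stay in $W$. The spheres and the polygons lift to $\tilde W$. So the full dg subquiver on $Q$ has a $G$-cover, with vertex set $G\times Q$. A \emph{lift} of $Y\in\cS$ is a finite-dimensional module $\tilde Y$ over this cover whose direct image is isomorphic to $Y$. By (\ref{two}),
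\begin{equation}\label{sum}
\Hom^\Lambda(X,Y)\quad=\quad\bigoplus_{u\in G}\Hom^\Lambda(u\tilde X,\tilde Y).
\end{equation}

\begin{lemma}\label{lift}
Every $Y\in\cS$ has a lift, unique up to isomorphism and the action of $G$.
\end{lemma}

\begin{proof}
We use only $\Hom(Y,Y)=\CC$ and $\Hom(Y,Y[1])=0$. Uniqueness follows from (\ref{sum}), since one component of an isomorphism must be an isomorphism.

Consider all subgroups $G'\subset G$, and all modules $Y'$ with zero differential over the corresponding intermediate cover whose direct image is $Y$. They have the same total dimension, and they inherit the two properties above. Let $\Sigma$ be the full subquiver on the support of $Y'$; it is connected. Choose $(G',Y')$ so that $\Sigma$ has the largest number of vertices and, subject to this, the least number of arrows. We may replace $G'$ by the image of $\pi_1(\Sigma)$, which is finitely generated.

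Suppose $G'\ne1$. Then $G'$ maps onto $\ZZ$. This gives a $\ZZ$-grading of the dg algebra of $\Sigma$, and so a family of modules $Y'_\zeta$, $\zeta\in\CC^*$. The complexes (\ref{two}) for $R\Hom(Y',Y'_\zeta)$ form a finite complex of free $\CC[\zeta^{\pm1}]$-modules, whose first cohomology vanishes at $\zeta=1$. By base change, the identity extends to morphisms $Y'\to Y'_\zeta$ near $\zeta=1$, and these are isomorphisms. The $\zeta$ with $Y'_\zeta\cong Y'$ form a subgroup, which is thus all of $\CC^*$.

In particular $Y'_{-1}\cong Y'$. The pull-back of $Y'$ to the double cover defined by $G'\to\ZZ/2$ then has endomorphism algebra $\CC\times\CC$. So it splits, and either summand has direct image $Y'$. By maximality the support of such a summand maps bijectively to the vertices of $\Sigma$. By minimality it contains a lift of every arrow. So the double cover is trivial over $\Sigma$, which is a contradiction.
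\end{proof}

Let $\mathsf M$ be the free left $\FF[G]$-module with basis $e_q$, $q\in Q$. The dimension vector of a lift defines a class $y\in\mathsf M$ for each $Y\in\cS$, unique up to $G$. By (\ref{two}) the pairing
$$\langle y,x\rangle\quad=\quad\sum_{u\in G}\dim\Hom^\Lambda(u\tilde X,\tilde Y)\,u\quad\in\ \FF[G]$$
depends only on dimension vectors. It is the pull-back of the equivariant intersection form under
\begin{equation}\label{hom}
\mathsf M\longrightarrow H_2(\tilde W;\FF),\qquad e_q\mapsto[\tilde L_q].
\end{equation}
In particular it is Hermitian. For $X\in\cS$ we have $\langle x,x\rangle=1+u$ with $u=u^{-1}$. As $G$ is torsion free, $\langle x,x\rangle=0$.

By (\ref{sum}) the evaluation map defining $T_XY$ lifts. Hence $T_XY\in\cS$ has class $y+\langle y,x\rangle x$. This formula defines a $G$-linear isometric involution of $\mathsf M$, so it also describes $T_X^{-1}$. Thus every word $\omega$ in twists along members of $\cS$ determines an isometry $\omega_*$, which takes a class of $Y$ to a class of $\omega Y$. For words in the $\tau_q$, the Picard--Lefschetz formula shows that (\ref{hom}) intertwines $\omega_*$ with the monodromy.

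Let $y_i$ be the class of $Y_i$ which maps to $[\tilde V_i]$. It is the image of some $ue_q$ under a word in the $\tau_q$.

\begin{lemma}\label{hol}
If $\omega$ is a word in the $\tau_q$ representing $c^M\rho(\beta_1,\beta_2)$, then $\omega_*y_i=\beta_iy_i$.
\end{lemma}

\begin{proof}
By lemma \ref{recog} we have $\omega Y_i\sim Y_i$, so $\omega_*y_i=uy_i$ for some $u\in G$. By lemma \ref{top}(2), $(u-\beta_i)\langle y_i,e_q\rangle=0$ for all $q$. If all these pairings were zero, then $[V_i]$ would be fixed modulo $2$ by $\pi_1(\Omega^\circ)$. But $s$ exchanges the distinct classes $[V_1]$ and $[V_2]$. Since $\FF[G]$ has no zero divisors, $u=\beta_i$.
\end{proof}

\begin{prop}\label{swap}
Let $\Theta=c^M\rho(\beta_1,\beta_2)$. Suppose that some word $s'$ in twists along members of $\cS$ commutes with $\Theta$ on objects and satisfies $s'Y_1\sim Y_2$. Then $\beta_1$ and $\beta_2$ are conjugate in $G$.
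\end{prop}

\begin{proof}
Write $s'_*y_1=uy_2$, and let $\omega=s'^{-1}\Theta^{-1}s'\Theta$. By lemma \ref{hol},
$$\omega_*y_1=\alpha y_1,\qquad \alpha=\beta_1u\beta_2^{-1}u^{-1}\in N .$$
We must show that $\alpha=1$.

Since $\omega$ fixes all objects, each vector $b$ of the $\FF$-basis $\{u'e_q\}$ satisfies $\omega_*b=a(b)b$ for some $a(b)\in G$. Join $b$ to $b'$ if $1$ occurs in $\langle b,b'\rangle$. In this case $u'\mapsto a(b)u'a(b')^{-1}$ permutes the finite support of $\langle b,b'\rangle$. It also preserves the bi-invariant order, so it fixes $1$. Hence $a$ is constant on the components of this graph.

The span of each component is invariant under all $\tau_{q*}$. So $y_1$ lies in the span of a single component $\mathcal C$, and $a=\alpha$ on $\mathcal C$. For every $\beta\in N$ this span also contains $\rho(\beta,1)_*y_1=\beta y_1$, and so $\beta\mathcal C=\mathcal C$. From $a(\beta b)=\beta a(b)\beta^{-1}$ we conclude that $\alpha$ is central in $N$. But $N$ is free of rank at least two.
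\end{proof}

\section{Conclusion}

We can now assemble the proof. Choose $d_0$ so that (\ref{gap}) and lemmas \ref{formal} and \ref{shift} hold for all $n\ge3$ and $d\ge d_0$, and fix such a pair.

Let $\cY$ be the set of objects belonging to a finite generating set of meridians of $\Pi$. Write $\rho(\gamma,\gamma)$ as a word in these meridians. By induction, its $j$-th power takes each member of $\cY$ to an iterated extension of objects $\lambda Y$ with $Y\in\cY$ and $|\deg\lambda|\le Cj$, for some constant $C$. Fix an integer $M$ with $M\deg\lambda_c<-C$, and put
$$\Theta=c^M\rho(\gamma,\gamma),\qquad\Theta_v=c^M\rho(\gamma,\gamma_v).$$

From $v$ we can compute a word for $\Theta_v$ in the generators $t_i$. Let $\ell_v$ be its length plus the length of a fixed word for $\Theta$. Let $C_1$ be an integer bounding the change of $m$ under each $t_i^{\pm1}$. Set $M_v=C_1\ell_v+1$, and
$$\Phi_v=\Theta\,(m_1m_2)^{M_v},\qquad\Phi'_v=\Theta_v\,(m_1m_2)^{M_v}.$$
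These elements are computable from $v$. The Main Theorem is therefore a consequence of the following more precise statement.

\begin{thm}
If $v\in H$, then $\Phi_v$ and $\Phi'_v$ are conjugate in $B_{n,d}$. If they are conjugate in $\Gamma_{n,d}$, then $v\in H$.
\end{thm}

\begin{proof}
The first assertion follows from proposition \ref{wild} and lemma \ref{nodes}(3), since $c$ commutes with $\Pi$.

Suppose the two elements are conjugate in $\Gamma_{n,d}$. They have the same exponent sum, because $\gamma$ and $\gamma_v$ agree in $H_1(N)$. By the last sentence of theorem \ref{pres}, they are then conjugate in $\tilde\Gamma_{n,d}$. By proposition \ref{action} there is an exact autoequivalence $\Psi$ of $\cD$ with $\Psi\Phi_v\Psi^{-1}=\Phi'_v$.

We first recover the two nodes. By lemma \ref{recog} we have $\Phi_vY_i\cong\lambda Y_i$, and the factor $(m_1m_2)^{M_v}$ contributes at most $M_v(1-\kappa)\le-M_v$ to $\deg\lambda$. The object $Y=\Psi Y_i$ satisfies
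$$(m_1m_2)^{M_vj}\,Y\quad\cong\quad\Theta_v^{-j}\lambda^jY .$$
The value of $m$ on the right is at least $m(Y)+j(M_v-C_1\ell_v)$, which tends to infinity. By lemma \ref{recog}(2), $\Psi$ permutes $Y_1,Y_2$ up to $\Lambda$. So it commutes with $m_1m_2$, and
$$\Psi\,\Theta\,\Psi^{-1}\quad=\quad\Theta_v .$$

By the choice of $M$, the word $\Theta_v$ and the set $\Psi\cY$ satisfy the hypothesis of proposition \ref{escape}. Hence $\Psi\cY\subset\cS$. The element $s\in\Pi$ is a word in twists along members of $\cY$. So $s'=\Psi s\Psi^{-1}$ is a word in twists along members of $\cS$. By lemma \ref{nodes}(2) it commutes with $\Theta_v$ and exchanges $Y_1,Y_2$ up to $\Lambda$.

By proposition \ref{swap}, $\gamma$ and $\gamma_v$ are conjugate in $G$. By proposition \ref{wild}, $v\in H$.
\end{proof}

\subsection{Remarks}

The same elements show that the conjugacy problem is unsolvable in every finitely generated group through which $B_{3,r}\to\Gamma_{n,d}$ factors, for instance in $\tilde\Gamma_{n,d}$. We have not estimated $d_0$.

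The thickening of $E$ needs three affine variables, so the case of plane curves is not covered. Neither is the case of small degree and large dimension. The argument also leaves open whether the word problem in $\Gamma_{n,d}$ is solvable.

\begin{thebibliography}{99}
\small
\bibitem{bs} E.~Brieskorn, K.~Saito, Artin-Gruppen und Coxeter-Gruppen, Invent. Math. 17 (1972).
\bibitem{bpp} N.~Broomhead, D.~Pauksztello, D.~Ploog, Discrete derived categories I: homomorphisms, autoequivalences and t-structures, Math. Z. 285 (2017).
\bibitem{ct} J.~Carlson, D.~Toledo, Discriminant complements and kernels of monodromy representations, Duke Math. J. 97 (1999).
\bibitem{de} P.~Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, Invent. Math. 17 (1972).
\bibitem{dl} I.~Dolgachev, A.~Libgober, On the fundamental group of the complement to a discriminant variety, Lecture Notes in Math. 862 (1981).
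\bibitem{fu} M.~Futaki, K.~Ueda, Homological mirror symmetry for Brieskorn--Pham singularities, Selecta Math. 17 (2011).
\bibitem{ga} F.~Garside, The braid group and other groups, Quart. J. Math. 20 (1969).
\bibitem{hs} D.~Halpern-Leistner, I.~Shipman, Autoequivalences of derived categories via geometric invariant theory, Adv. Math. 303 (2016).
\bibitem{hi} H.~Hironaka, Stratification and flatness, in: Real and complex singularities (Oslo 1976).
\bibitem{ho} J.~Howie, On pairs of 2-complexes and systems of equations over groups, J. Reine Angew. Math. 324 (1981).
\bibitem{ke} B.~Keller, Deriving DG categories, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).
\bibitem{kls} R.~Kent, C.~Leininger, S.~Schleimer, Trees and mapping class groups, J. Reine Angew. Math. 637 (2009).
\bibitem{kr} D.~Kim, D.~Rolfsen, An ordering for groups of pure braids and fibre-type hyperplane arrangements, Canad. J. Math. 55 (2003).
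\bibitem{kra} I.~Kra, On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces, Acta Math. 146 (1981).
\bibitem{lt} E.~Liberman, M.~Teicher, The Hurwitz equivalence problem is undecidable, preprint (2005).
\bibitem{l1} M.~L\"onne, Fundamental groups of spaces of smooth projective hypersurfaces, arXiv:math/0608346; cf.\ Duke Math. J. 150 (2009).
\bibitem{l2} M.~L\"onne, Fundamental group of discriminant complements of Brieskorn--Pham polynomials, C. R. Math. Acad. Sci. Paris 345 (2007).
\bibitem{mih} K.~A.~Mihailova, The occurrence problem for direct products of groups, Dokl. Akad. Nauk SSSR 119 (1958).
\bibitem{mil} C.~F.~Miller III, On group-theoretic decision problems and their classification, Ann. of Math. Studies 68 (1971).
\bibitem{sa} N.~Salter, On the topology of some linear systems of hyperelliptic curves in Hirzebruch surfaces, arXiv:2611.14386.
\bibitem{se1} P.~Seidel, Graded Lagrangian submanifolds, Bull. Soc. Math. France 128 (2000).
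\bibitem{se2} P.~Seidel, Fukaya categories and Picard--Lefschetz theory, EMS (2008).
\bibitem{se3} P.~Seidel, A biased view of symplectic cohomology, Current Developments in Mathematics 2006.
\bibitem{se4} P.~Seidel, Picard--Lefschetz theory and dilating $\CC^*$-actions, J. Topol. 8 (2015).
\bibitem{st} P.~Seidel, R.~Thomas, Braid group actions on derived categories of coherent sheaves, Duke Math. J. 108 (2001).
\end{thebibliography}

\end{document}
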